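# Majority Has No Linear-Size Monotone Circuits: A Lower Bound for Propagating Cardinality Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether the majority function has monotone circuits of linear size is a classical question of circuit complexity. Its counterpart in constraint solving asks whether cardinality constraints have linear-size clausal encodings on which unit propagation detects every violation. We answer both questions negatively. We represent propagation by a positive rule set, and prove that every such rule set, recursive or not, that decides whether more than $k \le n/2$ of its $n$ inputs are true has size $\Omega(n\log\log k)$. In particular, majority requires $\Omega(n\log\log n)$ monotone gates. The earlier lower bounds known to us are linear in $n$. The result extends to approximate counting and to circuits that compute the median with minimum and maximum gates.

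## 1. Introduction

Many constraint solvers translate their input to clauses and leave the inference to unit propagation. Such a translation is judged by its size and by how much propagation derives from it. The two criteria are in conflict, and the conflict is one of circuit complexity. Arbitrary encodings can simulate arbitrary circuits. Encodings on which propagation detects inconsistency correspond, up to a polynomial, to *monotone* circuits [Bessiere et al. 2009]. This correspondence yields superpolynomial lower bounds for some global constraints. It is too coarse to say anything about constraints whose encodings are already almost linear.

In this paper we study the most common constraint of that kind. Consider a depot with $k$ charging points and $n$ vehicles, and let $v_i$ state that vehicle $i$ is assigned a charging point. Every plan must satisfy

$$v_1+\dots+v_n\le k. \tag{1}$$

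Once $k+1$ vehicles have been assigned a point, a solver should report a conflict without first deciding about the other vehicles. A binary counter encodes (1) in linear size, but lacks this property [Sinz 2005]. Unary counters and sorting networks have it [Bailleux and Boufkhad 2003; Eén and Sörensson 2006; Asín et al. 2011]. With the network of Ajtai et al. [1983], they reach size $O(n\log k)$. Can the dependence on $k$ be removed?

For $k=\lfloor n/2\rfloor$, the corresponding question about circuits is whether majority has monotone circuits of linear size. The upper bound is again $O(n\log n)$. Bloniarz [1979] and Dunne [1984] proved linear lower bounds, the latter about $3.5n$; see [Wegener 1987] for an overview. To our knowledge, no superlinear bound has been proved since. Superlinear bounds are known for comparator networks [Alekseev 1969], in which a value cannot be used twice. They are also known for monotone circuits that sort or merge [Lamagna and Savage 1974; Pippenger and Valiant 1976], which have many outputs. Neither kind of bound covers a general monotone circuit with one output.

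We prove a lower bound of $\Omega(n\log\log k)$ for both the encodings and the circuits. This rules out linear size, although it does not match the upper bound.

Our starting point is an idea of Wittocx, Denecker and Bruynooghe [2013]. They split every atom into a "certainly true" and a "certainly false" atom, and introduce auxiliary predicates for subformulas. Propagation then becomes the least model of a negation-free rule set. They use this representation to implement propagation, and do not consider lower bounds. We use it because it loses only a constant factor in size, provided that recursion is kept. We therefore prove our bound directly for recursive rule sets. Monotone circuits are a special case.

The proof shows that in a small rule set, most inputs can be *hidden*. After a few other inputs have been made true, the consequences of such an input stay within a small zone of its own. We hide many inputs at once and use them to cross the threshold unnoticed.

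Section 3 reduces propagation to a normal form, Section 4 proves the bound, and Section 5 presents applications. The proofs of the auxiliary results are in Appendix A.

## 2. Preliminaries

We write $[n]$ for $\{1,\dots,n\}$, with $[0]=\emptyset$. Logarithms are binary.

### 2.1 Positive Rule Sets and Monotone Circuits

**Definition 2.1.** A *rule* has the form $h\leftarrow b_1\wedge\dots\wedge b_w$, where $w\ge0$ and $h,b_1,\dots,b_w$ are propositional atoms. A *positive rule set* $\Delta$ is a finite set of rules with $n$ *input atoms* $x_1,\dots,x_n$, which occur in no head, and a *goal atom*, which occurs in some rule. Its size $|\Delta|$ is the number of occurrences of atoms in it. It *accepts* $A\subseteq[n]$ if the goal belongs to the least model of $\Delta\cup\{x_i\mid i\in A\}$, and *rejects* $A$ otherwise.

**Definition 2.2.** Let $1\le d\le k\le n/2$ be integers. A rule set *$(k,d)$-separates* if it rejects every set of size at most $k$ and accepts every set of size at least $k+d$.

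The case $d=1$ is exact counting.

A *monotone circuit* is an acyclic circuit of binary $\wedge$- and $\vee$-gates, with unrestricted fan-out. An $\wedge$-gate is one rule of size three, and an $\vee$-gate is two rules of size two. A circuit with $g$ gates therefore gives a rule set of size at most $4g$. The converse is not immediate, since cycles can make monotone circuits smaller [Rivest 1977].

### 2.2 Encodings and Unit Propagation

A clause is a nonempty set of literals. The *length* $\|F\|$ of a set of clauses $F$ is the sum of their sizes.

*Unit propagation* starts from a set of literals. It repeatedly adds a literal $\ell$ of a clause, provided that the complements of all other literals of that clause are present. It reaches a *conflict* if it obtains two complementary literals.

**Definition 2.3.** A set of clauses $F$, over $v_1,\dots,v_n$ and auxiliary variables, *encodes* (1) if the assignments to $v_1,\dots,v_n$ that extend to a model of $F$ are exactly those satisfying (1). It *detects violations* if unit propagation from $\{v_i\mid i\in A\}$ reaches a conflict whenever $|A|>k$.

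An arc consistent encoding derives $\neg v_j$ for all remaining $j$ as soon as $k$ variables are true. Hence arc consistent encodings, and in particular propagation complete ones, detect violations.

## 3. From Unit Propagation to Networks

In this section we bring unit propagation into a form in which every atom has a bounded number of neighbours. Both steps of the transformation preserve size up to a constant factor.

### 3.1 Representing Unit Propagation by a Positive Rule Set

Following Wittocx et al. [2013], we introduce two atoms $v_{\rm ct}$ and $v_{\rm cf}$ for each variable $v$. We write $\langle v\rangle=v_{\rm ct}$ and $\langle\neg v\rangle=v_{\rm cf}$. A clause with $w$ literals would naturally give $w$ rules of size $w$. Auxiliary atoms for its prefixes and suffixes avoid this quadratic growth.

**Definition 3.1.** The rule set $\Delta_F$ has goal $\mathit{Conflict}$ and contains the following rules.

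- For each $i\in[n]$, the rule $\langle v_i\rangle\leftarrow x_i$.
- For each variable $v$, the rule $\mathit{Conflict}\leftarrow v_{\rm ct}\wedge v_{\rm cf}$.
- For each clause $\{\ell_1,\dots,\ell_w\}$, with new atoms $p_0,\dots,p_w,q_1,\dots,q_{w+1}$, the facts $p_0$ and $q_{w+1}$ and, for $i\in[w]$, the rules

$$p_i\leftarrow p_{i-1}\wedge\langle\neg\ell_i\rangle,\qquad q_i\leftarrow q_{i+1}\wedge\langle\neg\ell_i\rangle,\qquad \langle\ell_i\rangle\leftarrow p_{i-1}\wedge q_{i+1}.$$

**Proposition 3.2.** *Let $1\le k\le n/2$. If $F$ encodes (1) and detects violations, then $\Delta_F$ $(k,1)$-separates and $|\Delta_F|\le16\|F\|$.*

In general $\Delta_F$ is recursive. Unfolding it into an acyclic circuit multiplies its size by the number of propagation rounds, which would destroy a bound of order $n\log\log k$.

### 3.2 From Rule Sets to Networks

**Definition 3.3.** A *network* is a finite directed graph, possibly with cycles, in which every node has at most two predecessors and at most two successors. It has $n$ *input nodes* $x_1,\dots,x_n$ without predecessors, and a *goal node*. Every node other than an input is labelled $\wedge$ or $\vee$.

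A set $Y$ of nodes *triggers* an $\wedge$-node if it contains all its predecessors, and an $\vee$-node if it contains at least one. It is *closed* if it contains every node that it triggers. For $A\subseteq[n]$, $\mathrm{cl}(A)$ is the least closed set containing $\{x_i\mid i\in A\}$. The network *accepts* $A$ if the goal is in $\mathrm{cl}(A)$.

The operator $\mathrm{cl}$ is monotone, and $x_j\in\mathrm{cl}(A)$ iff $j\in A$. Separation is defined for networks as in Definition 2.2.

**Proposition 3.4.** *For every positive rule set $\Delta$ with $n$ inputs, some network with at most $n+3|\Delta|$ nodes accepts the same sets.*

**Example 3.5.** The sequential counter for $k=1$ is the network given by

$$p_j=p_{j-1}\vee x_j,\qquad c_j=p_{j-1}\wedge x_j\qquad(j\ge2),\qquad\qquad q_j=q_{j-1}\vee c_j\qquad(j\ge3),$$

where $p_1$ stands for $x_1$ and $q_2$ for $c_2$. Its goal is $q_n$. It accepts exactly the sets with at least two elements.

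## 4. A Superlinear Lower Bound

For the rest of this section, fix a network with $s$ nodes that $(k,d)$-separates. Let

$$R=\lceil 8s/n\rceil,\qquad K=2R+1 .$$

Since $s\ge n$, we have $R\ge8$ and $K\ge17$. Our aim is to bound $k/d$ in terms of $R$.

### 4.1 Owners and Zones

A *context* is a pair $(B,a)$ of a set $B\subseteq[n]$ and an integer $a\ge1$. The inputs in the *background* $B$ are true. In addition, at most $a$ further inputs may be used to derive a node.

**Definition 4.1.** The *owner* $\mathrm{own}_{B,a}(g)$ of a node $g$ is the least $j\in\{0,\dots,n\}$ such that $g\in\mathrm{cl}(B\cup M)$ for some $M\subseteq[j]$ with $|M|\le a$. If there is no such $j$, the owner is $\infty$.

Measuring a wire by the number of true inputs needed to switch it on goes back to Alekseev [1969]. Here we combine this measure with an order on the inputs, so that each node is assigned to at most one input.

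Directly from the definition,

$$B\subseteq B'\text{ and }a\le a'\quad\text{imply}\quad \mathrm{own}_{B',a'}(g)\le\mathrm{own}_{B,a}(g). \tag{2}$$

Also, $\mathrm{own}_{B,a}(x_j)=j$ whenever $j\notin B$. The following notions are relative to a context $(B,a)$.

**Definition 4.2.** Let $j\in[n]\setminus B$.

- The *zone* $Z_j$ is the set of nodes reachable from $x_j$ by a directed path all of whose nodes have owner $j$. It includes $x_j$.
- The *frontier* $F_j$ is the set of nodes outside $Z_j$ that have a predecessor in $Z_j$.
- A node of $F_j$ is *settled* if its owner is less than $j$, and *dormant* if its owner is greater than $j$.
- The index $j$ is *good* if $|Z_j|\le R$ and the goal is not in $Z_j$.

Different zones are disjoint. A frontier node cannot have owner $j$, so it is either settled or dormant. If $j$ is good, then $|F_j|\le2R$, and every node of $F_j$ is reachable from $x_j$ by a path with at most $R$ edges.

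Let $j$ be good. For each settled $g\in F_j$, fix a set $M_g\subseteq[j-1]$ with $|M_g|\le a$ and $g\in\mathrm{cl}(B\cup M_g)$. The *mask* $A_j$ is the union of these sets. It satisfies

$$A_j\subseteq[j-1],\qquad |A_j\cup\{j\}|\le 2Ra+1\le Ka, \tag{3}$$

and $\mathrm{cl}(B\cup A_j)$ contains all settled nodes of $F_j$.

**Example 4.3.** Take the network of Example 3.5 and $j\ge3$. In the context $(\emptyset,1)$ we have $Z_j=\{x_j\}$. The frontier consists of the settled node $p_j$ and the dormant node $c_j$. We can take $\{1\}$ as the mask. However, this mask enables $x_j$ to switch on $c_j$.

In the context $(\emptyset,2)$ we have $Z_j=\{x_j,c_j\}$. Both frontier nodes $p_j$ and $q_j$ are now settled, and we can take $\{1,2\}$ as the mask. Once $x_1$ and $x_2$ are true, input $x_j$ affects nothing outside its zone.

**Lemma 4.4.** *If $|B|<k$, then at least $3n/8$ indices are good.*

### 4.2 Hiding Inputs

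A mask neutralizes the settled part of a frontier. As Example 4.3 shows, a dormant node may still wake up. The next definition accounts for this, whether the cause is the mask or a larger background.

**Definition 4.5.** A set $B'\supseteq B$ *disturbs* a good index $j$ if some dormant $g\in F_j$ has $\mathrm{own}_{B',Ka}(g)\le j$.

**Lemma 4.6.** *Let $j$ be good, and let $B'\supseteq B$ not disturb $j$. If $B\cup A_j\subseteq W\subseteq B'\cup A_j$, then*

$$\mathrm{cl}(W\cup\{j\})\subseteq\mathrm{cl}(W)\cup Z_j. \tag{4}$$

One hidden input is not enough. We may have to pad $W$ up to size $k$, and the last element of the padding may wake a dormant node. We therefore use hidden inputs as the final part of the padding, which requires that they do not interact. Two different good indices $i$ and $j$ *clash* if some node has a predecessor in $Z_i$ and a predecessor in $Z_j$.

**Lemma 4.7.** *Each good index clashes with at most $K-1$ others. Moreover, let $H$ be a set of good indices no two of which clash, and let $W$ satisfy (4) for all $j\in H$. If the network rejects $W$, then it rejects $W\cup H$.*

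### 4.3 Enlarging the Background

Suppose that the background is $r$ elements short of $k$. We can spend most of this slack on masks for many good indices, leaving a slack of $r'$. If enough of these indices remain undisturbed, they carry us past $k+d$ without deriving the goal. A correct network must prevent this. By choosing the indices at random, we show that it has to disturb a constant fraction of *all* inputs.

**Proposition 4.8.** *Let $(B,a)$ be a context with $|B|=k-r$. Let $r'$ be an integer such that*

$$d\le r'\qquad\text{and}\qquad(4K^2a+1)\,r'\le r\le n/16 .$$

*Then some $B'\supseteq B$ with $|B'|=k-r'$ disturbs at least $n/16$ good indices.*

### 4.4 Summary

Proposition 4.8 can be applied repeatedly as long as there is enough slack. On the other hand, an index can be disturbed only a bounded number of times, because each disturbance permanently changes a node near it.

**Theorem 4.9.** *If a network with $s$ nodes $(k,d)$-separates and $k\ge2d$, then*

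$$s>\frac n{36}\log\log\frac kd .$$

*Proof.* Let $T=2^{R+5}$ and $\rho=K^{T+2}$. We first show that $k/d<8\rho^T$.

Suppose otherwise. For $0\le t\le T$, put

$$a_t=K^t,\qquad r_t=d\rho^{T-t}.$$

Then $d\le r_t\le r_0\le k/8\le n/16$. For $t<T$ we have $4K^2a_t+1\le4K^{T+1}+1\le\rho$, and hence $(4K^2a_t+1)r_{t+1}\le r_t$.

Let $B_0$ be any set of size $k-r_0$. Proposition 4.8 yields sets $B_0\subseteq B_1\subseteq\dots\subseteq B_T$ with $|B_t|=k-r_t$, such that $B_{t+1}$ disturbs at least $n/16$ indices that are good in the context $(B_t,a_t)$.

Let $\Phi_t$ be the set of pairs $(j,g)$ such that $j\in[n]$, the node $g$ is reachable from $x_j$ by a path with at most $R$ edges, and $\mathrm{own}_{B_t,a_t}(g)\le j$. By (2), $\Phi_t\subseteq\Phi_{t+1}$.

If $B_{t+1}$ disturbs $j$, then some frontier node $g$ of $j$ satisfies

$$\mathrm{own}_{B_t,a_t}(g)>j\ge\mathrm{own}_{B_{t+1},a_{t+1}}(g),$$

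since $a_{t+1}=Ka_t$. As $j$ is good, $g$ is within $R$ edges of $x_j$. So $(j,g)\in\Phi_{t+1}\setminus\Phi_t$. It follows that

$$|\Phi_T|\ge Tn/16=2^{R+1}n .$$

But every node has at most two successors, so at most $2^{R+1}-1$ nodes are within $R$ edges of a given input. Hence $|\Phi_T|<2^{R+1}n$, a contradiction.

We conclude that $k/d<8K^{T(T+2)}<K^{(T+1)^2}$. Since $R\ge8$, we have $\log K\le2^{R-5}$, and therefore

$$\log(k/d)<2T^2\cdot2^{R-5}=2^{3R+6}\le2^{4R}.$$

Finally, $R\le8s/n+1\le9s/n$. Thus $\log\log(k/d)<4R\le36s/n$. ∎

Combining the theorem with Proposition 3.4 gives the bound for rule sets.

**Corollary 4.10.** *If a positive rule set $\Delta$ $(k,d)$-separates and $k\ge2d$, then*

$$|\Delta|>\frac n{108}\Bigl(\log\log\frac kd-36\Bigr).$$

### 4.5 Notes on Tightness

For $d=1$, the upper bound $O(n\log k)$ remains exponentially larger than our bound when both are measured per input. The main loss occurs in the estimate of $|\Phi_T|$. A good zone has at most $R$ nodes, but it may move when the context grows, so we count all $2^{O(R)}$ nodes near its input. We have not been able to avoid this loss. We made no attempt to optimize the constants.

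## 5. Applications

### 5.1 Majority and Threshold Functions

**Corollary 5.1.** *Let $\kappa=\min\{k,n-k-1\}\ge2$. Every monotone circuit that decides whether more than $k$ of its $n$ inputs are true has more than $n(\log\log\kappa-36)/432$ gates. In particular, majority requires $\Omega(n\log\log n)$ monotone gates.*

With negation, every threshold function has circuits of size $O(n)$ [Wegener 1987]. So negation saves an unbounded factor even for majority. The corollary also concerns fixed thresholds. Although each of them has linear monotone complexity, the number of gates per input cannot be bounded independently of $k$.

### 5.2 Encodings of Cardinality Constraints

**Corollary 5.2.** *Let $2\le k\le n/2$. Every encoding $F$ of (1) that detects violations satisfies*

$$\|F\|>\frac n{1728}(\log\log k-36).$$

No restriction is placed on the auxiliary variables or on the form of the clauses. Since encodings of linear length exist, the growing factor is the price of propagation alone. For clauses of bounded width, the same asymptotic bound holds for the number of clauses. We make no claim about the number of clauses when their width is unbounded.

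For comparison, Kučera et al. [2019] determined the number of clauses of propagation complete encodings for $k=1$ to be $2n+\Theta(\sqrt n)$.

### 5.3 Medians and Approximate Counting

On the values 0 and 1, minimum and maximum are $\wedge$ and $\vee$. Corollary 5.1 therefore implies that a circuit of binary minimum and maximum gates needs $\Omega(n\log\log n)$ gates to compute the median of $n$ numbers. This holds even though intermediate values may be reused freely. Adaptive comparison algorithms, in contrast, find the median in linear time [Blum et al. 1973].

Corollary 4.10 also applies when only large violations have to be detected. For every fixed $\delta>0$, linear-size monotone circuits distinguish at most $n/2$ true inputs from at least $(1/2+\delta)n$ true inputs [Hoory et al. 2006]. Take $k=\lfloor n/2\rfloor$ and $d=\lceil\delta n\rceil+1$. For small $\delta\ge1/n$, the corollary shows that such circuits need $\Omega(n\log\log(1/\delta))$ gates.

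## 6. Conclusions

We proved that counting by propagation requires superlinear size. The bound holds for all positive rule sets, and hence for monotone circuits and for unit propagation on arbitrary encodings.

The representation of propagation by negation-free rules is taken from Wittocx et al. [2013]. The relation between encodings and monotone circuits is due to Bessiere et al. [2009]. The closest lower bound argument is that of Alekseev [1969] for comparator networks, where each true input follows a single path. Zones, masks and the use of hidden inputs as padding are what allow us to handle fan-out and recursion.

The exact monotone complexity of majority, between $n\log\log n$ and $n\log n$, is not determined by this paper. Neither is the question whether recursion helps for this function.

## Appendix A. Proofs

### Proof of Proposition 3.2

In the least model, $p_i$ holds iff $\langle\neg\ell_1\rangle,\dots,\langle\neg\ell_i\rangle$ all hold. Similarly, $q_i$ holds iff $\langle\neg\ell_i\rangle,\dots,\langle\neg\ell_w\rangle$ all hold. So the rule for $\langle\ell_i\rangle$ performs exactly the unit propagation step for $\ell_i$ in that clause.

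By induction on derivations in both directions, $\langle\ell\rangle$ is derived from $A$ iff unit propagation from $\{v_i\mid i\in A\}$ derives $\ell$. Here propagation is continued past conflicts. Hence $\Delta_F$ accepts $A$ iff propagation reaches a conflict.

If $|A|>k$, this happens by assumption. If $|A|\le k$, then $F$ has a model in which all $v_i$ with $i\in A$ are true. All derived literals hold in that model, so there is no conflict.

A clause with $w$ literals contributes $9w+2\le11w$ to the size. Each variable contributes 3, and each input contributes 2. Every $v_i$ occurs in $F$, because (1) depends on it. So there are at most $\|F\|$ variables and at most $\|F\|$ inputs. The total is at most $16\|F\|$. ∎

### Proof of Proposition 3.4

The network has a node for each atom, and is built from three kinds of paths.

1. For an atom $b$ with $c$ occurrences in bodies, add a path $b\to b^1\to\dots\to b^c$ of new $\vee$-nodes. The copy $b^i$ serves the $i$th occurrence.
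2. For a rule with $w\ge1$ body atoms, add a path of $w$ new $\wedge$-nodes. The $i$th of them has, as an additional predecessor, the copy serving the $i$th body atom. The last one represents the rule. A rule with an empty body is represented by an $\wedge$-node without predecessors.
3. For an atom $h$ that heads $e\ge1$ rules, add a path of $e$ $\vee$-nodes, the last of which is the node $h$. The $i$th of them has, as an additional predecessor, the node representing the $i$th rule. A non-input atom that heads no rule is an $\vee$-node without predecessors.

Every node has at most two predecessors and at most two successors. Apart from the inputs, each body occurrence accounts for at most three nodes, and each head occurrence for at most two.

The atoms in a closed set form a model of $\Delta$. Conversely, a model of $\Delta$ extends to a closed set with the same atoms, by evaluating the auxiliary nodes along their paths. So the atoms in $\mathrm{cl}(A)$ form the least model for input $A$. ∎

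### Proof of Lemma 4.4

Since the zones are disjoint, at most $s/(R+1)<n/8$ of them have more than $R$ nodes, and at most one contains the goal. Moreover, $|B|+1\le k\le n/2$. So at least $n-|B|-1-n/8\ge3n/8$ indices are good. ∎

### Proof of Lemma 4.6

Let

$$Y=\mathrm{cl}(W\cup\{j\})\cap\bigl(\mathrm{cl}(W)\cup Z_j\bigr).$$

This set contains $x_i$ for every $i\in W\cup\{j\}$. It therefore suffices to show that $Y$ is closed.

Let $g$ be triggered by $Y$. Then $g\in\mathrm{cl}(W\cup\{j\})$. If $\mathrm{cl}(W)$ also triggers $g$, then $g\in\mathrm{cl}(W)$, so $g\in Y$. Otherwise $g$ has a predecessor in $Y\setminus\mathrm{cl}(W)\subseteq Z_j$. Hence $g\in Z_j\cup F_j$, and there are three cases.

- If $g\in Z_j$, then $g\in Y$.
- If $g$ is settled, then $g\in\mathrm{cl}(B\cup A_j)\subseteq\mathrm{cl}(W)$, so $g\in Y$.
- Suppose that $g$ is dormant. We have $g\in\mathrm{cl}(W\cup\{j\})\subseteq\mathrm{cl}(B'\cup A_j\cup\{j\})$. By (3), $A_j\cup\{j\}$ is a subset of $[j]$ of size at most $Ka$. Thus $\mathrm{own}_{B',Ka}(g)\le j$, which contradicts the assumption that $B'$ does not disturb $j$. ∎

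### Proof of Lemma 4.7

If $j$ is good, at most $2R=K-1$ nodes have a predecessor in $Z_j$. Each of them has at most one other predecessor, which lies in at most one zone. This proves the first claim.

For the second claim, let

$$Y=\mathrm{cl}(W)\cup\bigcup_{j\in H}\mathrm{cl}(W\cup\{j\}).$$

We show that $Y$ is closed. An $\vee$-node triggered by $Y$ is triggered by one of the closed sets in this union, so it belongs to $Y$.

Now let $g$ be an $\wedge$-node triggered by $Y$. If all its predecessors are in $\mathrm{cl}(W)$, then $g\in\mathrm{cl}(W)$. Otherwise, by (4), each predecessor outside $\mathrm{cl}(W)$ lies in $\mathrm{cl}(W\cup\{j\})\cap Z_j$ for some $j\in H$. Since no two indices in $H$ clash, this $j$ is the same for all such predecessors. Then $\mathrm{cl}(W\cup\{j\})$ contains every predecessor of $g$, and hence $g$ itself.

As $Y$ contains all inputs of $W\cup H$, we obtain

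$$\mathrm{cl}(W\cup H)\subseteq Y\subseteq\mathrm{cl}(W)\cup\bigcup_{j\in H}Z_j .$$

The goal is not in $\mathrm{cl}(W)$, and it is not in the zone of any good index. So $W\cup H$ is rejected. ∎

### Proof of Proposition 4.8

Assume that every $B'\supseteq B$ of size $k-r'$ disturbs fewer than $n/16$ good indices. Let $G$ be the set of good indices, and let $m=4Kr'$. Then $m\le r\le n/16$, and $|G|\ge3n/8$ by Lemma 4.4.

*Backgrounds built from masks.* For $J\subseteq G$ with $|J|\le m$, let

$$U(J)=B\cup\bigcup_{j\in J}A_j .$$

By (3),

$$|U(J)|\le k-r+mKa=k-r+4K^2ar'\le k-r' .$$

Let $p(J)$ be the least $p\ge0$ with $|U(J)\cup[p]|\ge k-r'$, and put $W(J)=U(J)\cup[p(J)]$. Then $W(J)\supseteq B$, and $W(J)$ has exactly $k-r'$ elements.

For $j\in J$ we have $U(J)=U(J\setminus\{j\})\cup A_j$, and so $p(J)\le p(J\setminus\{j\})$. Therefore

$$B\cup A_j\ \subseteq\ W(J)\ \subseteq\ W(J\setminus\{j\})\cup A_j. \tag{5}$$

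*Choosing the indices.* Let $J'\subseteq G$ have size $m-1$. Say that $J'$ *spoils* an index $j\in G\setminus J'$ if $j\in W(J')$ or $W(J')$ disturbs $j$.

Good indices are not in $B$, so at most $r$ of them lie in $W(J')$. By our assumption, $J'$ then spoils fewer than $r+n/16\le n/8$ indices. On the other hand, $|G\setminus J'|\ge3n/8-n/16>n/4$. So $J'$ spoils less than half of $G\setminus J'$.

Choose an $m$-element set $J\subseteq G$ uniformly at random, and then $j\in J$ uniformly at random. Given $J'=J\setminus\{j\}$, the index $j$ is uniform in $G\setminus J'$. Hence $J\setminus\{j\}$ spoils $j$ with probability less than $1/2$. We can therefore fix a set $J$ in which at least $m/2$ elements $j$ are not spoiled by $J\setminus\{j\}$.

By Lemma 4.7, each of these elements clashes with at most $K-1$ others. A greedy choice among them gives a set $H$ without clashes such that

$$|H|\ge\frac m{2K}=2r' .$$

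*Crossing the threshold.* Let $W=W(J)$ and $j\in H$. The set $W(J\setminus\{j\})$ does not disturb $j$. By (5), Lemma 4.6 applies with $B'=W(J\setminus\{j\})$, so (4) holds. Furthermore, $j\notin W(J\setminus\{j\})$ and $j\notin A_j$, so $j\notin W$ by (5).

The network rejects $W$, because $|W|=k-r'\le k$. By Lemma 4.7, it also rejects $W\cup H$. But

$$|W\cup H|\ge k-r'+2r'\ge k+d .$$

This contradicts the fact that the network $(k,d)$-separates. ∎

### Proof of Corollaries 5.1 and 5.2

Consider a circuit as in Corollary 5.1, with $g$ gates. Exchanging $\wedge$ and $\vee$ gives a circuit of the same size that decides whether more than $n-k-1$ inputs are true. We may therefore assume that $k=\kappa$, so that $k\le n/2$. The circuit yields a rule set of size at most $4g$ that $(\kappa,1)$-separates, and Corollary 4.10 applies. For majority, take $k=\lfloor n/2\rfloor$.

Corollary 5.2 follows by applying Corollary 4.10 to $\Delta_F$ and using Proposition 3.2. ∎
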